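\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\al}{\alpha}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\newcommand{\Herm}{\mathop{\rm Herm}\nolimits}

\begin{document}

\title{Huygens' Principle for Hyperbolic Operators of Arbitrary Order}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find how thin the support of the fundamental solution of a hyperbolic
operator with constant coefficients can be. If the principal part depends on all
$n\ge 2$ variables, the dimension of the support is at least $2\sqrt n-1$, and
among homogeneous operators equality holds only for G\aa rding's Hermitian
determinant. There is a similar bound for every Riesz distribution. Its extremal
cases are exactly the determinants of simple Euclidean Jordan algebras. It follows
that the wave operator is the only Huygens operator of any order in four
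variables. Other irreducible homogeneous Huygens operators exist exactly for
$n\ge 6$. No strictly hyperbolic operator of order greater than two is Huygens,
even with variable coefficients.
\end{abstract}

\maketitle

\section*{Introduction}

Let $P(\partial)$ be a hyperbolic operator with constant coefficients in $\R^n$
and $E$ its forward fundamental solution. The operator satisfies {\it Huygens'
principle} if the support of $E$ has no interior points, so that signals
propagate without tails. The wave operator has this property for even $n\ge4$.
Hadamard \cite{Ha} asked which other operators have it. For operators of second
order his problem has a large literature, see \cite{Gu}.

For operators of higher order, Petrovsky \cite{P} and Atiyah, Bott and G\aa rding
\cite{ABG} expressed $E$ by integrals over cycles in the complement of the complex
characteristic variety. This turns the vanishing of $E$ in a domain into a
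homological question, and it is one of the main sources of Picard--Lefschetz
theory, see \cite{V2}. The criterion is hard to apply when nothing is known about
the singularities of the characteristic variety, and the interesting Huygens
operators have very singular ones. G\aa rding \cite{G1} found that the fundamental
solution of the determinant on Hermitian matrices lives on the matrices of rank at
most one. Similar examples come from all symmetric cones \cite{FK} and from many
homogeneous cones \cite{VG}. We do not know of an earlier converse statement valid
for arbitrary hyperbolic polynomials.

We prove such a converse. It bounds the number of variables by the dimension of
the support, and shows that symmetric cones are the only extremal cases. Nothing
is assumed about the order, the multiplicities, the singularities or the
symmetries of the operator. For $n=4$ this solves Hadamard's problem for
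scalar operators of any order with constant coefficients. For $n\ge6$ we do not classify
all Huygens operators. Example 2 below shows that they are abundant.
\medskip

The plan of the proof was suggested by Vassiliev's paper \cite{V1}, although we
do not use its formulae. There the monodromy at a stratum is reduced to a
transversal slice, and twisted coefficients are admitted from the start. We make a
reduction of this kind on the Fourier side, passing from the hyperbolicity cone to
a face. Each step multiplies the symbol by the square root of a determinant, so
ramified symbols appear even if one starts with $1/P$.

Our bound has the same form as Zak's bound for smooth projective varieties
\cite{Z}, which also leads to Jordan algebras. His theorem does not apply here,
because the supports may be singular and reducible. Lemma 4 on spaces of symmetric
matrices is in the spirit of Kuiper \cite{Ku} and of Friedland and Loewy
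\cite{FL}. The treatment of faces in \S\,3.2 follows Renegar \cite{R}. The degree
count in \S\,4.4 comes from the theory of polynomially integrable bodies
\cite{Ag}, \cite{KMY}; see \cite{Sh} for the recent solution of Arnold's related
problem on convex bodies.
\medskip

{\bf Conventions.} Symbols are functions of $\xi$, distributions live in the dual
space with coordinate $x$, and $\xi\cdot x$ is the pairing. Positive constant
factors in symbols are ignored. The determinant of a matrix of size $0$ is $1$.
The sign $\Box$ closes a proof.

\section{Riesz distributions and statement of the problem}

A real homogeneous polynomial $P$ with $P(\theta)>0$ is {\it hyperbolic} with
respect to $\theta$ if all roots of $\tau\mapsto P(\xi+\tau\theta)$ are real for
every real $\xi$. Its {\it cone} $\Gamma(P)$ is the component of $\{P\neq0\}$
containing $\theta$. It consists of those $\xi$ for which all these roots are
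negative. We use the following standard facts \cite{G2}, \cite[I, \S\,3]{ABG}.
\begin{itemize}
\item $\Gamma(P)$ is convex, and $P$ is hyperbolic with respect to each of its
points.
\item The factors of $P$, the derivative $\partial_\theta P$, and the restrictions
of $P$ to subspaces containing $\theta$ are hyperbolic.
\item The multiplicity of $P$ at a real point $\xi$ equals that of the root
$\tau=0$ of $P(\xi+\tau\theta)$.
\item $\Gamma(P)$ contains a line if and only if $P$ is invariant under
translations along this line. If there is no such line, $P$ is called {\it
complete}.
\end{itemize}
An incomplete operator acts in fewer variables, so we consider only complete ones.
\medskip

{\bf Definition 1.} A {\it Riesz symbol} is a function
\begin{equation}\label{riesz}
a=P_1^{-\al_1}\cdots P_\nu^{-\al_\nu},\qquad \al_j>0,
\end{equation}
where the $P_j$ are pairwise non-proportional irreducible polynomials, hyperbolic
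with respect to the same $\theta$, and $\Gamma=\bigcap\Gamma(P_j)$ contains no
line. Its {\it Riesz distribution} $E_a$ is the tempered distribution supported in
the dual cone of $\Gamma$ whose Laplace transform on $\Gamma$ is $a$.
\medskip

If $a=1/P$, then $E_a$ is the fundamental solution of $P(\partial)$.
\medskip

{\bf Notation.} For a non-zero analytic function $a$ on a connected open set, let
$I(a)$ be the ideal of polynomials $h$ with $h(\partial)a=0$. Let $Z(a)$ be its
complex zero set and $s(a)=\dim Z(a)$. If $a$ is homogeneous, then $I(a)$ is a
homogeneous ideal, and $s(a)=0$ exactly when $a$ is a polynomial.
\medskip

{\bf Proposition 1.} {\it The set $-Z(a)$ is the Zariski closure of $\supp E_a$,
and $\supp E_a$ contains a submanifold of dimension $s(a)$. The same holds for
$a=1/P$ if $P$ is a hyperbolic polynomial with lower order terms.}
\medskip

{\it Proof.} The equation $h(\partial)a=0$ is equivalent to $h(-x)E_a=0$. Since
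$E_a$ has finite order, it is killed by a power of any polynomial vanishing on its
support. This gives the first assertion.

By \cite{Be}, the function $a$ generates a holonomic module, and hence so does
$E_a$. Take a component of $-Z(a)$ of maximal dimension. Over a smooth Zariski
open subset $Z^\circ$ of it, the characteristic variety of this module is the
conormal bundle of $Z^\circ$. By \cite[Theorems 8.6.1 and 8.5.6]{Ho}, every
exterior normal to $\supp E_a$ at a point of $Z^\circ$ is conormal to $Z^\circ$.
So $\supp E_a\cap Z^\circ$ is open in $Z^\circ(\R)$. It is non-empty by Zariski
density. \quad $\Box$
\medskip

Thus $s(a)=\dim\supp E_a$, and Huygens' principle means that $s(1/P)<n$.
\medskip

{\bf Example 1} (see \cite[Chapters V and VII]{FK}). The simple Euclidean Jordan
algebras of rank $k\ge2$ are listed below, together with their Peirce constants
$\mu$:
\begin{center}
\begin{tabular}{|l|ccccc|}
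\hline
algebra & Lorentz & $\Herm_k(\R)$ & $\Herm_k(\C)$ & $\Herm_k({\bf H})$ &
$\Herm_3({\bf O})$\\
\hline
rank & $2$ & $k$ & $k$ & $k$ & $3$\\
$\mu$ & any integer $\ge1$ & $1$ & $2$ & $4$ & $8$\\
\hline
\end{tabular}
\end{center}
The determinant $\Delta$ is an irreducible complete hyperbolic polynomial of
degree $k$. The Riesz distribution of $\Delta^{-\mu/2}$ is a measure whose support
is the set of non-negative elements of rank at most one. Here
\begin{equation}\label{jordan}
n=k+\mu k(k-1)/2,\qquad s=1+\mu(k-1).
\end{equation}

{\bf Example 2.} Let $A(\xi)=\sum\xi_jA_j$ be a pencil of $n$ linearly independent
Hermitian $k\times k$ matrices with $A(\theta)>0$. Then $P=\det A$ is complete and
$$1/P(\xi)=\pi^{-k}\int_{\C^k}e^{-v^*A(\xi)v}\,dv .$$
So $E$ is the image of Lebesgue measure under a quadratic map that is constant on
the circles $e^{i\varphi}v$, and $s\le2k-1$. Every such operator with $n\ge2k$ is
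Huygens.
\medskip

The problem is to find how small $s(a)$ can be for a given $n$, and for which
symbols.

\section{Main results}

In Theorems 1 and 2, $a$ is a Riesz symbol (\ref{riesz}) on $\R^n$, the number
$\al>0$ satisfies $\al_j\ge\al$ for all $j$, and $s=\dim\supp E_a$.
\bigskip

{\bf Theorem 1.} {\it If $s<n$, then $s\ge2\al+1$ and}
\begin{equation}\label{bound}
n\le\frac{(s+1)(s+2\al-1)}{4\al}.
\end{equation}

{\bf Theorem 2.} {\it The following conditions are equivalent:

a) $s<n$, and equality holds in (\ref{bound});

b) $\R^n$ can be identified with a simple Euclidean Jordan algebra of rank at
least $2$ and Peirce constant $2\al$, so that $\Gamma$ is its positive cone and
$a=\Delta^{-\al}$.}
\bigskip

{\bf Corollary 1.} {\it Let $P(\partial)$ be a hyperbolic operator with constant
coefficients in $n\ge2$ variables, with complete principal part. Then
$$\dim\supp E\ge2\sqrt n-1 .$$
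If equality holds, the principal part is, up to a linear change of variables and a
constant factor, the determinant on $\Herm_k(\C)$, where $n=k^2$.}
\bigskip

{\bf Corollary 2.} {\it Suppose that such an operator satisfies Huygens' principle
and $n\le4$. Then $n=4$, and the operator is the wave operator, up to a linear
change of variables, a constant factor and conjugation by an exponential.}
\bigskip

{\bf Theorem 3.} {\it For $n\ge2$, an irreducible complete homogeneous Huygens
operator other than the wave operator exists if and only if $n\ge6$.}
\bigskip

For a strictly hyperbolic operator with variable coefficients, Huygens' principle
at a point means that near this point the forward fundamental solution with pole
there is supported on the characteristic conoid.
\bigskip

{\bf Theorem 4.} {\it a) Let $P$ be a homogeneous hyperbolic polynomial of degree
$m\ge2$ such that $dP\neq0$ on $\partial\Gamma(P)\setminus0$. If $P(\partial)$ is
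Huygens, then $m=2$ and $n$ is even.

b) If a strictly hyperbolic scalar operator of order $m\ge2$ with $C^\infty$
coefficients in $n\ge2$ variables satisfies Huygens' principle at one point, then
$m=2$ and $n$ is even.}
\bigskip

Throughout the proofs we put
$$\mu=2\al,\qquad \beta(D)=\frac{D(D+2-\mu)}{2\mu}.$$
The function $\beta$ is strictly increasing for $D\ge\mu$, and
\begin{equation}\label{beta}
\beta(0)=0,\qquad\beta(\mu)=1,\qquad\beta(D+\mu)=\beta(D)+D+1 .
\end{equation}
Inequality (\ref{bound}) says that $n\le\beta(s-1+\mu)=s+\beta(s-1)$.

\section{Reduction to a face}

We first enlarge the class of symbols so that it is closed under the reduction.
\medskip

{\bf Definition 2.} A {\it stage} is a real vector space $V$ with the following
data:
\begin{itemize}
\item non-constant polynomials $S_j$, hyperbolic with respect to the same
$\theta$, such that $\Gamma=\bigcap\Gamma(S_j)$ contains no line;
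\item numbers $\al_j\ge\al$;
\item a linear map $M$ from $V$ to the symmetric matrices of some size $D\ge0$,
positive definite on $\Gamma$.
\end{itemize}
The {\it symbol} of the stage is $a=(\det M)^{1/2}\prod S_j^{-\al_j}$. We allow
$V=0$, with $a=1$.
\medskip

A Riesz symbol is the symbol of a stage with $D=0$.

Call $\xi_0\in\partial\Gamma$ {\it regular} if exactly one irreducible factor $Q$
of $\det M\cdot\prod S_j$ vanishes at $\xi_0$, if $dQ(\xi_0)\ne0$, and if the Gauss
map of $\{Q=0\}$ has constant rank near $\xi_0$. Regular points are dense in
$\partial\Gamma$. We normalize $Q$ to be positive on $\Gamma$. Let $m$ and $k_j$ be
the multiplicities of $Q$ in $\det M$ and in $S_j$. At least one $k_j$ is positive.
Near $\xi_0$ the symbol is $Q^e$ times a positive analytic function, where
$$e=m/2-\sum\al_jk_j .$$
We call $\xi_0$ {\it active} if $e\notin\{0,1,2,\dots\}$. Note that $m$ is the
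corank of $M(\xi_0)$, because both are equal to the order of
$\det M(\xi_0+\tau\theta)$ at $\tau=0$.

\subsection{Adapted coordinates}

Let $\xi_0$ be regular, and let $\Sigma$ be a small piece of $\partial\Gamma$
around it. Normalize the conormals $x$ of $\Sigma$ by $\theta\cdot x=1$. They are
non-negative on $\overline\Gamma$. If the Gauss map has rank $\rho$, they form a
manifold $x(v)$, $v\in\R^\rho$, and we let $x_0=x(0)$ be the conormal at $\xi_0$.
Put
$$t=\xi\cdot x_0,\qquad w_i=\xi\cdot\partial_ix(0),\qquad F=\{t=w=0\}.$$
Then $\dim F=\dim V-1-\rho$. Choose a complement of $F$ containing $\theta$, and
let $y$ be the projection onto $F$. In the coordinates $(t,w,y)$ we have
$\theta=\partial/\partial t$, and $\Sigma$ is a graph $t=\varphi(w,y)$. For
$y\in F$ put
$$N(y)=\bigl(y\cdot\partial_i\partial_jx(0)\bigr)_{i,j},\qquad
g(y)=\partial_\theta Q(y).$$
Thus $N$ is a linear pencil of symmetric matrices of size $\rho$.
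\medskip

{\bf Lemma 1.} {\it a) Near $\xi_0$, the fibre of the Gauss map over $x_0$ is $F$.
On the whole of $F$ we have $Q=0$ and $dQ=g\,x_0$.

b) For $y\in F$ near $\xi_0$ we have $\varphi(0,y)=0$, $\varphi_w(0,y)=0$ and
$\varphi_{ww}(0,y)=N(y)^{-1}$.

c) $N\ge0$ on $F\cap\overline\Gamma$, and $N(\xi_0)>0$.

d) Every irreducible factor of $\det N$ divides $g$.}
\medskip

{\it Proof.} A point $\xi\in\Sigma$ with conormal $x(v)$ satisfies
$\xi\cdot x(v)=0$ and $d\xi\cdot x(v)=0$. Hence $\xi\cdot\partial_ix(v)=0$ for all
$i$. So the fibre over $x_0$ lies in $F$. It has the same dimension as $F$, and a)
follows.

Differentiating $\xi\cdot\partial_ix(v)=0$ at a point of $F$ gives
$dw=-N(y)\,dv$. The $w_i$ are independent functions on $\Sigma$, so $N(y)$ is
invertible. The equation $d\xi\cdot x(v)=0$ gives $\varphi_w=-v+O(|v|^2)$. This
proves b).

For $y\in F\cap\overline\Gamma$ the function $y\cdot x(v)$ is non-negative and
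vanishes at $v=0$. Its Hessian there is $N(y)$, which proves c).

Finally, $N^{-1}=\varphi_{ww}=-Q_{ww}/g$ on $F$ near $\xi_0$. Hence
$g^\rho=\pm\det N\cdot\det Q_{ww}$ on $F$. \quad $\Box$

\subsection{The stage on the face}

Put $S_j'=\partial_\theta^{k_j}S_j|_F$. For $y\in F$ we have
$S_j(y+\tau\theta)=\tau^{k_j}S_j'(y)/k_j!+\cdots$.

The matrices $M(y)$ are non-negative for all $y\in F$ near $\xi_0$. Since $\xi_0$
is the midpoint of $y$ and $2\xi_0-y$, every such $M(y)$ kills
$K=\ker M(\xi_0)$. By linearity this holds for all $y\in F$. Let $M^\flat(y)$ be
the form induced on $\R^D/K$, and put $M'=M^\flat\oplus N$.
\medskip

{\bf Lemma 2.} {\it The non-constant polynomials among the $S_j'$, their exponents
$\al_j$, and the pencil $M'$ form a stage on $F$, with $\xi_0$ in the role of
$\theta$. Its size is $D-m+\rho$, and near $\xi_0$ its symbol is}
\begin{equation}\label{aprime}
a'(y)=(\det N(y))^{1/2}\lim_{\tau\to+0}\tau^{-e}a(y+\tau\theta).
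\end{equation}

{\it Proof.} The polynomial $S_j(\xi_0+\tau\theta)$ has a root of multiplicity
$k_j$ at $0$, and its other roots are negative. By Rolle's theorem, $\xi_0$ lies in
the cone of $\partial_\theta^{k_j}S_j$. So $S_j'$ is hyperbolic with respect to
$\xi_0$.

As $y$ moves in $\Gamma(S_j')$, the root $0$ of $S_j(y+\tau\theta)$ keeps
multiplicity $k_j$. Therefore the other roots stay negative. Hence
$\Gamma'=\bigcap\Gamma(S_j')$ lies in $\overline\Gamma$ and contains no line.

The pencil $M'$ is non-negative on the open convex set $\Gamma'$ and positive
definite at $\xi_0$. So it is positive definite on $\Gamma'$. Finally,
$\det M(y+\tau\theta)=c\,\tau^m\det M^\flat(y)+\cdots$ with a constant $c>0$, which
gives (\ref{aprime}). \quad $\Box$

\subsection{Behaviour of the support}

The next lemma is the analytic part of the reduction.
\medskip

{\bf Lemma 3.} {\it If $\xi_0$ is active, then $s(a)\ge1+\rho+s(a')$.}
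\medskip

{\it Proof.} Near $\xi_0$ write $a=(t-\varphi)^eB$ with $B$ analytic, and consider
the distribution $u=(t-\varphi+i0)^eB$. By analytic continuation, $h(\partial)u=0$
for every $h\in I(a)$.

The Fourier transform of $(\tau+i0)^e$ is a constant multiple of
$\lambda_+^{-e-1}$. The constant is $2\pi e^{i\pi e/2}$ divided by the value of
the Gamma function at $-e$, see \cite[Example 7.1.17]{Ho}. It is not zero, because
$\xi_0$ is active.

Let $\psi$ be a test function supported near $\xi_0$. In
$\langle u,\psi e^{-i\lambda t}\rangle$ we integrate first in $t$. This gives an
oscillatory integral with phase $-\lambda\varphi(w,y)$ and an amplitude that has
an asymptotic expansion in $1/\lambda$. We then apply the method of stationary
phase in $w$. By Lemma 1b) and (\ref{aprime}),
\begin{equation}\label{phase}
\langle u,\psi e^{-i\lambda t}\rangle=c\,\lambda^{-e-1-\rho/2}
\Bigl(\int_Fa'\psi\,dy+O(\lambda^{-1})\Bigr),\qquad\lambda\to+\infty,
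\end{equation}
where $c\ne0$ does not depend on $\psi$.

Let $h\in I(a)$ be non-zero and homogeneous, and let $h^*$ be the lowest term in
the Taylor expansion of $h$ at $x_0$. Then
$$0=\langle u,h(-\partial)(\psi e^{-i\lambda t})\rangle
=\langle u,e^{-i\lambda t}\,h(i\lambda x_0-\partial)\psi\rangle .$$
The operator $h(i\lambda x_0-\partial)$ is a polynomial in $\lambda$ whose leading
coefficient is a non-zero multiple of $h^*(-\partial)$. By (\ref{phase}),
$$\int_Fa'\,h^*(-\partial)\psi\,dy=0\qquad\text{for all }\psi .$$
The derivatives of $\psi$ in $t$ and $w$ can be prescribed independently along
$F$. So if we expand $h^*$ in the variables dual to $(t,w)$, all the coefficients
lie in $I(a')$. Thus $h^*$ vanishes on $\C^{1+\rho}\times Z(a')$.

Since $I(a)$ is homogeneous, the forms $h^*$ define the tangent cone of $Z(a)$ at
$x_0$. This tangent cone therefore has dimension at least $1+\rho+s(a')$, and its
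dimension does not exceed $s(a)$. \quad $\Box$

\subsection{Stages without active points}

Here the stage is controlled by linear algebra.
\medskip

{\bf Lemma 4.} {\it Let $W$ be a space of real symmetric matrices of size $D\ge1$
that contains a positive definite matrix. Suppose that every singular non-negative
matrix in $W$, including $0$, has corank at least $\mu$. Then:

a) $D\ge\mu$ and $\dim W\le\beta(D)$;

b) if $\dim W=\beta(D)$, then either $D=\mu$ or $D\ge2\mu$, and
$\dim Wv\le D-\mu+1$ for all $v\in\R^D$.}
\medskip

{\it Proof.} We may assume that $W$ contains the identity. Let $L\in W$ be a
singular non-negative matrix of the least possible corank $m\ge\mu$. Then the
lowest eigenvalue of every matrix in $W$ has multiplicity at least $m$. Put
$K=\ker L$ and $D'=D-m$. If $D'=0$, then $W$ consists of scalar matrices and both
assertions are clear. So let $D'>0$.

Write $A\in W$ in blocks with respect to $K\oplus K^\perp$:
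$$A=\begin{pmatrix}A_0&B\\B^T&C\end{pmatrix}.$$
For small $\varepsilon$, the $m$ eigenvalues of $L+\varepsilon A$ close to $0$ are
all equal to one number $\lambda$. Hence the Schur complement vanishes:
$$\varepsilon A_0-\lambda-\varepsilon^2B(L+\varepsilon C-\lambda)^{-1}B^T=0,$$
where $L$ is regarded as a matrix on $K^\perp$. The terms of order $\varepsilon$
show that $A_0$ is scalar. If $A_0=0$, the terms of order $\varepsilon^2$ show that
$BL^{-1}B^T$ is scalar.

Fix a unit vector $v_0\in K$. We see that $Av_0\in\R v_0\oplus K^\perp$, and that
$Av_0=0$ implies $A_0=0$ and $B=0$. So for $W'=\{A\in W:AK=0\}$ we get
\begin{equation}\label{step}
\dim W=\dim Wv_0+\dim W'\le1+D'+\dim W'.
\end{equation}

The space $W'$, regarded on $K^\perp$, contains the positive definite matrix $L$.
It also satisfies the hypothesis of the lemma. Indeed, let $A\in W'$ be
non-negative, of corank $j\ge1$ on $K^\perp$. Then $A-\varepsilon L$ has exactly
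$j$ negative eigenvalues for small $\varepsilon>0$, so $j\ge m$.

By induction, $D'\ge\mu$ and $\dim W'\le\beta(D')$. By (\ref{beta}) and
(\ref{step}),
$$\dim W\le\beta(D'+\mu)\le\beta(D),$$
which proves a).

In case of equality, $m=\mu$, $D\ge2\mu$ and $Wv_0=\R v_0\oplus K^\perp$. For small
$A\in W$ let $\Pi(A)$ be the projector onto the lowest eigenspace of $L+A$. The
derivative of $A\mapsto\Pi(A)v_0$ at $0$ is $A\mapsto-L^{-1}B^Tv_0$, and it maps
$W$ onto $K^\perp$. So the map $(A,v)\mapsto\Pi(A)v$ from $W\times K$ to $\R^D$ is
a submersion at $(0,v_0)$.

Thus every $v$ near $v_0$ lies in the kernel of a non-negative matrix of corank
$m$ from $W$. The argument above, applied to that matrix, gives
$\dim Wv\le D-\mu+1$. This algebraic condition holds on an open set, and hence for
all $v$. \quad $\Box$
\medskip

{\bf Lemma 5.} {\it If a stage with $V\ne0$ has no active points, then
$\Gamma=\{M>0\}$, the map $M$ is injective, and $W=M(V)$ satisfies the hypotheses
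of Lemma 4. In particular, $D\ge\mu$ and $\dim V\le\beta(D)$.}
\medskip

{\it Proof.} At every regular point $e\ge0$, so the corank $m$ of $M$ is at least
$2\al$. By semicontinuity the corank is at least $\mu$ on the whole of
$\partial\Gamma$. So $\partial\Gamma$ does not meet the convex set $\{M>0\}$, which
contains $\Gamma$. Hence these two sets coincide. As $\Gamma$ contains no line, $M$
is injective. \quad $\Box$

\section{Proofs of the main results}

\subsection{Theorem 1 and its corollaries}

Start with the stage given by $a$. As long as there is an active point, choose one
and pass to the stage on the corresponding face. At the start all exponents are
negative, so at least one step is made, and any regular point may be used for it.

Suppose that the process stops after $l\ge1$ steps with ranks
$\rho_1,\dots,\rho_l$, at a stage $V_l$ with symbol $a_l$ and size $D$. Put
$R=\sum\rho_i$. By Lemmas 2 and 3,
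\begin{equation}\label{count}
n=l+R+\dim V_l,\qquad s\ge l+R+s(a_l),\qquad D\le R .
\end{equation}
If $s<n$, then $V_l\ne0$. By Lemma 5, $\mu\le D\le R\le s-l$. In particular
$s\ge\mu+1$, and
\begin{equation}\label{final}
n\le s+\beta(D)\le s+\beta(s-1).
\end{equation}
This proves Theorem 1. \quad $\Box$
\medskip

We deduce the corollaries from Theorems 1 and 2. Let $P_0$ be the principal part
of $P$, and let $h\in I(1/P)$. Substituting $\lambda\xi$ for $\xi$ and letting
$\lambda\to\infty$, we see that the lowest homogeneous part of $h$ lies in
$I(1/P_0)$. So $Z(1/P_0)$ is contained in the tangent cone of $Z(1/P)$ at $0$, and
$s(1/P_0)\le s(1/P)$.

For $\al=1$, inequality (\ref{bound}) reads $n\le(s+1)^2/4$. If $s=n\ge2$, this
inequality holds strictly. The algebras with Peirce constant $2$ are the
$\Herm_k(\C)$. This proves Corollary 1.

If $s<n\le4$, then $s=3$ and $n=4$, so $P_0$ is the Lorentz quadratic form. After
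conjugation by an exponential, $P=P_0+c$. For $c\ne0$ the fundamental solution is
a non-zero analytic function inside the light cone, expressed by a Bessel
function. So $c=0$, and Corollary 2 follows. \quad $\Box$

\subsection{Theorem 2}

Condition b) implies a) by (\ref{jordan}). We prove the converse by induction on
$n$.
\medskip

{\bf Step 1. The face is a Jordan algebra.} Equality in (\ref{count}) and
(\ref{final}) shows that, for every regular point $\xi_0\in\partial\Gamma$, the
process stops after one step. Moreover,
$$\rho=s-1,\qquad\dim F=\beta(\rho),\qquad s(a')=0 .$$
So $a'=(\det N)^{1/2}\prod(P_j')^{-\al_j}$ is a polynomial.

The factor $Q$ is one of the $P_j$, and the corresponding $P_j'$ is $g$. By Lemma
1d), every irreducible factor of $\det N$ divides $g$. Since $a'$ is a polynomial,
each such factor has multiplicity at least $2\al$ in $\det N$. In view of Lemma 5,
$G=(\det N)^{-1/2}$ is a Riesz symbol on $F$ with all exponents at least $\al$.

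We have
$$G(y)=\pi^{-\rho/2}\int_{\R^\rho}e^{-v^TN(y)v}\,dv .$$
So $E_G$ is supported in the closure of the image of the quadratic map
$\R^\rho\to F^*$ defined by $N$. The rank of this map at $v$ is $\dim N(F)v$. By
Lemma 4b), $s(G)\le\rho-\mu+1$.

If $\rho=\mu$, then $F$ is a line. We regard it as the Jordan algebra of rank
$r=1$, with determinant $\Delta(y)=y$. Otherwise $\rho\ge2\mu$, and (\ref{beta})
gives $\dim F=\beta(\rho)>\rho-\mu+1\ge s(G)$. By Theorem 1,
$$\beta(\rho)=\dim F\le\beta(s(G)+\mu-1)\le\beta(\rho).$$
So $G$ satisfies condition a). By induction, $F$ is a simple Euclidean Jordan
algebra of some rank $r\ge2$ with Peirce constant $\mu$. In both cases
\begin{equation}\label{detN}
\det N=\Delta^\mu,\qquad\rho=\mu r .
\end{equation}

Since $a'=\Delta^\al\prod(P_j')^{-\al_j}$ is a polynomial and $\Delta$ is
irreducible, only one $P_j'$ can be non-constant. That one is proportional to
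$\Delta$, and its exponent is $\al$. Now $g$ is non-constant, being divisible by
$\Delta$, and for $P_j\ne Q$ the polynomial $P_j'=P_j|_F$ is non-constant too.
Hence
$$a=Q^{-\al},\qquad g={\rm const}\cdot\Delta,\qquad\deg Q=r+1 .$$

The positive cone of $F$ is homogeneous, so we may take $\xi_0$ as the unit. We
may also assume that $N(\xi_0)$ is the identity. By (\ref{detN}), the eigenvalues
of $N(y)$ are those of $y$, each repeated $\mu$ times. So $N$ sends the idempotents
of a Jordan frame to orthogonal projectors of rank $\mu$ whose sum is the identity.
By the spectral theorem $N(y^2)=N(y)^2$. Thus $N$ is a representation of $F$ on
$\R^{\mu r}$.
\medskip

{\bf Step 2. Points of multiplicity $r$.} Let $Y$ be the set of points of
$\overline\Gamma$ at which $Q$ has multiplicity exactly $r$. It is a semialgebraic
cone. We claim that
\begin{equation}\label{dimY}
\dim Y\ge1+\rho .
\end{equation}

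Let $c\in F$ be a positive multiple of a primitive idempotent. Then
$\partial_\theta Q(c+\tau\xi_0)=g(c+\tau\xi_0)$ has a zero of order $r-1$ at
$\tau=0$. Both $\xi_0$ and $\theta$ lie in the cone of $\partial_\theta Q$, so the
same is true of $\partial_\theta Q(c+\tau\theta)$. Since $Q(c)=0$, we get $c\in Y$.
These points $c$ form a set of dimension $1+\mu(r-1)$, and $N(c)$ has rank $\mu$.

All this applies to every conormal $x(v)$ close to $x_0$. Denote the corresponding
space and pencil by $F_v$ and $N_v$; the parametrization $x(v)$ may be chosen
semialgebraic. The set
$$\{(v,c):\ c\in Y\cap F_v,\ {\rm rank}\,N_v(c)\ge\mu\}$$
has dimension at least $\rho+1+\mu(r-1)=2\rho+1-\mu$. Its fibre over $c$ consists
of critical points of the function $v\mapsto c\cdot x(v)$ at which the Hessian has
rank at least $\mu$. So each fibre has dimension at most $\rho-\mu$, and
(\ref{dimY}) follows.
\medskip

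{\bf Step 3. Normal form.} Choose $c\in Y$ near which $Y$ is a manifold of
dimension $\dim Y$, and let $T$ be its tangent space at $c$. Then $c\in T$. Since
$\deg Q=r+1$, the lowest Taylor term of $Q$ at $c$ is $\partial_cQ$.

For $w\in T$ there are points $c_\varepsilon=c+\varepsilon w+O(\varepsilon^2)$ of
$Y$, and $Q$ vanishes to order $r$ at each of them. Expanding $Q$ at
$c_\varepsilon$ and at $c$, we obtain for all $\eta$
\begin{equation}\label{two}
\partial_cQ(\eta+w)=\partial_cQ(\eta),\qquad
Q(c+\varepsilon w+\varepsilon^2\eta)=O(\varepsilon^{2r}).
\end{equation}

The function $c\cdot x(v)$ is non-negative. It does not vanish identically.
Otherwise $\partial_cQ$ would vanish on $\Sigma$, hence everywhere, and $Q$ would
be incomplete. Moving $\xi_0$ and rescaling $c$, we may assume that $c\cdot x_0=1$.

By Lemma 1a), $\partial_cQ=g$ on $F$. The polynomial $g$ is complete, so the first
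identity in (\ref{two}) gives $T\cap F=0$. As $n=1+\rho+\dim F$, inequality
(\ref{dimY}) now yields
$$\R^n=\R c\oplus T_0\oplus F,\qquad T_0=\{w\in T:w\cdot x_0=0\}.$$

Write $\xi=tc+w+y$ accordingly. By the second identity in (\ref{two}), $Q$ contains
only terms whose degrees $i,j,k$ in $t,w,y$ satisfy $j+2k\ge2r$. Since
$i+j+k=r+1$, this means that $2i+j\le2$. The terms with $i=0$ and $j\le1$ vanish by
Lemma 1a). Hence
$$Q=t\,g(y)-q_y(w),$$
where $q_y$ is a quadratic form on $T_0$.

The Hessian of the function $t=\xi\cdot x_0$ on $\Sigma$ at a point of $F$ does not
depend on the choice of coordinates. Computing it from this formula and from Lemma
1b), we get, after rescaling $w$,
\begin{equation}\label{normal}
Q={\rm const}\cdot\Delta(y)\bigl(t-w^TN(y)^{-1}w\bigr),\qquad w\in\R^{\mu r}.
\end{equation}

{\bf Step 4. Identification.} If $r=1$, then (\ref{normal}) is the Lorentz form
$ty-|w|^2$ in $\mu+2$ variables.

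If $r=2$, a representation of $F$ on $\R^{2\mu}$ is a system of $\mu+1$
anticommuting symmetric involutions. By Hurwitz's theorem, $\mu\in\{1,2,4,8\}$. Up
to an automorphism of $F$, the representation is then the standard action of
$\Herm_2({\bf A})$ on ${\bf A}^2$, where ${\bf A}$ is the division algebra
$\R,\C,{\bf H}$ or ${\bf O}$ of dimension $\mu$.

If $r\ge3$, then $F=\Herm_r({\bf A})$ with ${\bf A}=\R,\C$ or ${\bf H}$, because
$\Herm_3({\bf O})$ has no non-zero representations. The only representation of
dimension $\mu r$ is ${\bf A}^r$. For these facts see \cite{J}, \cite{FK}.

In the last two cases (\ref{normal}) is the expansion of the determinant on
$\Herm_{r+1}({\bf A})$ along the first row and column. In all cases $\Gamma$ and
the positive cone coincide near $\xi_0$, so they are the same component of
$\{Q\ne0\}$. \quad $\Box$

\subsection{Theorem 3}

For $n\ge6$ take $k=[n/2]$, so that $k\ge3$ and $2k\le n\le k^2$. A general pencil
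in Example 2 has irreducible determinant by Bertini's theorem, and it gives a
Huygens operator of order $k$. The case $n\le4$ is Corollary 2.

Now let $n=5$, and suppose that $P$ is irreducible, complete and Huygens. Run the
process of \S\,4.1 with $\al=1$. We have $\rho_1\ne0$, because $P$ is not linear.
If $\rho_1=3$, the next symbol is a half-integer power of one variable. Then a
second step is made, and $s\ge5$. So $\rho_1$ is $1$ or $2$, and $\dim F\ge2$.
Since $\beta(2)=1$, Lemma 5 shows that $l\ge2$.

Now (\ref{count}) and Lemma 5 leave only one possibility:
$$l=2,\qquad D=R=2,\qquad\dim V_2=1,\qquad s(a_2)=0 .$$
The numerator of $a_2$ has degree $1$, its denominator is non-constant, and $a_2$
is a polynomial. So this denominator has degree exactly $1$. Let $Q_2$ be the
factor of $g$ used in the second step.

Suppose that $\rho_1=\rho_2=1$. Then $\det N$ is a linear factor of $g$, while
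$Q_2$ is not linear. Each of them contributes at least $1$ to the degree of the
denominator of $a_2$, a contradiction.

Suppose that $\rho_1=2$ and $\rho_2=0$. Since $D=R$, the factor $Q_2$ does not
divide $\det N$. Also $g$ is a power of $Q_2$ times one linear form $\ell$. By
Lemma 1d), $\det N$ is proportional to $\ell^2$. So all matrices $N(y)$ are
proportional to $N(\xi_0)$, and $N$ has a one-dimensional kernel in $F$.

This holds for every $v$ near $0$. Hence there is a smooth non-zero vector $y(v)$
orthogonal to $x(v)$ and to its first and second derivatives. Differentiating these
relations, we find that $\partial_ky\in F_v$ and that
$$N_v(\partial_ky)_{ij}=-y\cdot\partial_i\partial_j\partial_kx .$$
The right-hand side is symmetric in $i,j,k$. The left-hand side has the form
$\gamma_kH_{ij}$ with a non-degenerate $2\times2$ matrix $H$. This forces
$\gamma=0$, so $\partial_ky$ is proportional to $y$. Thus $y$ has constant
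direction, $\partial_yP$ vanishes on $\Sigma$, and $P$ is incomplete. This is again
a contradiction. \quad $\Box$

\subsection{Theorem 4}

a) The polynomial $P$ is complete, since the points of a line in $\overline\Gamma$
through $0$ would have multiplicity $m$. By Corollary 2, $n\ge4$. Choose a linear
function $\ell$ positive on $\overline\Gamma\setminus0$. Then
$O=\partial\Gamma\cap\{\ell=1\}$ is a smooth closed convex hypersurface of
dimension $n-2$.

Near a point of $O$ of positive curvature there are regular points with
$\rho=n-2$. For them $F$ is a line and $a'=y^{n/2-m}$. By Lemma 3, $a'$ is a
polynomial. So $n$ is even and $m\le n/2$.

Let $u$ be the measure $d\xi/dP$ on $\partial\Gamma$. It is locally finite at $0$,
because $m<n$. Take a non-zero $h\in I(1/P)$. Near $\partial\Gamma\setminus0$ the
measure $u$ is a multiple of $(P+i0)^{-1}-(P-i0)^{-1}$. Hence $h(\partial)u$ is
supported at $0$, and the Laplace transform of $u$ is a rational function whose
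denominator divides $h$. In polar coordinates this transform is a constant multiple
of
$$\int_O(\xi\cdot x)^{-(n-m)}\,d\sigma(\xi),$$
where $\sigma$ is a smooth positive measure on $O$.

Let $\eta$ be a generic linear function. The image of $\sigma$ under $\eta$ has a
density $A$ on the segment $\eta(O)$. By convexity, $A$ is smooth inside the
segment. Putting $x=\eta-\tau\ell$, we see that
$$\int A(z)(z-\tau)^{-(n-m)}\,dz$$
is a rational function of $\tau$. By the Sokhotski--Plemelj formula, the derivative
$A^{(n-m-1)}$ is supported at finitely many points. So inside the segment $A$ is a
non-zero polynomial of degree at most $n-m-2$.

By Sard's theorem, the minimum and the maximum of $\eta$ on $O$ are non-degenerate.
So $A$ vanishes to order $(n-4)/2$ at each end of the segment. Hence
$n-4\le n-m-2$, that is, $m=2$.
\medskip

b) Place the given point at $0$. Let $L$ be the operator, $P$ its principal symbol
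at $0$, and $E$ its fundamental solution with pole at $0$. The distributions
$E_\varepsilon(x)=\varepsilon^{n-m}E(\varepsilon x)$ are the forward fundamental
solutions of the operators
$\varepsilon^mL(\varepsilon x,\varepsilon^{-1}\partial)$. The coefficients of these
operators converge to those of $P(\partial)$, with all derivatives, on compact
sets.

The energy estimates for strictly hyperbolic operators \cite[\S\,23.2]{Ho}
therefore hold uniformly in $\varepsilon$. So the $E_\varepsilon$ are locally
bounded in a fixed Sobolev space. By uniqueness in the Cauchy problem, they
converge to the fundamental solution of $P(\partial)$.

On compact sets the rescaled conoids converge to the wave front cone of $P$, which
has dimension at most $n-1$. Thus $P(\partial)$ is Huygens, and a) applies.
\quad $\Box$

\end{document}
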